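\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\p{\partial}
\def\R{\mathbb R}
\def\A{\mathcal A}
\def\L{\mathcal L}
\def\M{\mathcal M}
\def\Y{\mathcal Y}
\def\bx{\mathbf x}
\def\curl{\operatorname{curl}}
\def\la{\langle}
\def\ra{\rangle}

\title[Global solutions of the 3-D Euler equations in physical vacuum]
{Global smooth solutions of the moving-boundary 3-D compressible Euler equations near a planar physical vacuum front}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35L65, 35L80, 35Q31, 35R35, 76N10}
\keywords{compressible Euler equations, free boundary problems, physical vacuum, global regularity, dispersion, resonances}

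\begin{document}

\begin{abstract}
We prove global regularity for the 3-D compressible Euler equations with moving physical vacuum boundary, for small, localized, irrotational perturbations of a polytropic atmosphere at rest. Equivalently, the uniformly accelerating planar vacuum front of the force-free equations is nonlinearly stable. The result holds for every adiabatic exponent $\gamma>1$ such that $1/(\gamma-1)$ is not an even integer, and so includes $\gamma=7/5$, $5/3$ and $2$. No symmetry, damping or expansion is assumed. The solutions are smooth up to the boundary for all time, decay like $1/t$, and scatter. This is in contrast with perturbations of a constant state, which form shocks. The proof rests on the fact that the vacuum boundary splits sound into infinitely many dispersive branches, among which there is no quadratic space-time resonance. For the excluded exponents we obtain a lifespan that is exponentially long in the inverse size of the data.
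\end{abstract}

\maketitle

\section{Introduction}

\subsection{The compressible Euler equations in Eulerian variables}
We write points of $\R^3$ as $\bx=(x,z)$, where $x\in\R^2$ and $z$ is the depth. A polytropic gas which fills a region $\Omega(t)$, is bounded by vacuum along $\Gamma(t)=\p\Omega(t)$, and is subject to unit gravity satisfies
\begin{subequations}\label{euler}
\begin{alignat}{2}
\rho[v_t+v\cdot\nabla v]+\nabla \mathsf p(\rho)&=\rho e_3\quad&&\text{in }\Omega(t),\\
\rho_t+\nabla\cdot(\rho v)&=0&&\text{in }\Omega(t),\\
\rho&=0&&\text{on }\Gamma(t),\\
\mathcal V(\Gamma(t))&=v\cdot n&&\text{on }\Gamma(t).
\end{alignat}
\end{subequations}
Here $\rho$ is the density, $v=(u,w)\in\R^2\times\R$ is the velocity, and $\mathcal V$ is the speed of the boundary along its normal $n$. We fix $\gamma>1$ and set
\[
\alpha=\frac1{\gamma-1},\qquad \mathsf p(\rho)=\frac{\rho^\gamma}{\alpha+1},\qquad h=\rho^{\gamma-1}.
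\]
The enthalpy $h$ is $\alpha$ times the squared sound speed. With $D_t=\p_t+v\cdot\nabla$, the equations in $\Omega(t)$ read
\begin{equation}\label{eulerh}
D_tv+\nabla h=e_3,\qquad D_th+\tfrac1\alpha h\,\nabla\cdot v=0.
\end{equation}

\subsection{Physical vacuum and the planar equilibrium}
The boundary is a \emph{physical vacuum} if $h$ vanishes on it to exactly first order \cite{Li}. The basic example is the atmosphere at rest,
\begin{equation}\label{static}
\Omega=\{z>0\},\qquad h=z,\qquad v=0 .
\end{equation}
The change of frame $(z,v)\mapsto(z-\frac12t^2,\,v-te_3)$ removes gravity from \eqref{euler}. It turns \eqref{static} into the accelerating planar front $h=z+\frac12t^2$, $v=-te_3$. Everything below is therefore also a statement about the force-free system studied by Coutand and Shkoller \cite{CS}.

\subsection{Fixing the domain}
When $\p_zh>0$ we use $y=h$ as the vertical coordinate and write
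\[
z=y+\zeta(t,x,y),\qquad (x,y)\in\mathbb H=\R^2\times(0,\infty).
\]
The vacuum boundary is the graph $z=\zeta(t,x,0)$. Let $\bar\p=(\p_1,\p_2)$, $\p=(\bar\p,\p_y)$ and $J=1+\zeta_y$. In the new coordinates
\[
\nabla=\p-J^{-1}(\p\zeta)\p_y,\qquad D_t=\p_t+u\cdot\bar\p+Y\p_y,\qquad Y=-\tfrac y\alpha\nabla\cdot v,
\]
and \eqref{eulerh} becomes a system for $U=(\zeta,v)$:
\begin{equation}\label{sys}
D_t\zeta=w+\tfrac y\alpha\nabla\cdot v,\qquad D_tv=\nabla\zeta\qquad\text{in }\mathbb H .
\end{equation}
We call a state $U$ \emph{admissible} if $U\in C_c^\infty(\overline{\mathbb H})$, $J>0$ and $\nabla\times v=0$. Its support may meet the boundary. An admissible state has a velocity potential which vanishes outside a compact set. We denote by $\psi$ this potential as a function of $(x,y)$, so that
\begin{equation}\label{psi}
\p\psi=v+w\,\p\zeta .
\end{equation}
The linearized equations are
\begin{equation}\label{linear}
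\psi_t=\zeta,\qquad \zeta_t=-\A\psi,\qquad \A=-\tfrac1\alpha\bigl(y\,\p\cdot\p+\alpha\,\p_y\bigr).
\end{equation}

\subsection{The higher-order energy function}\label{sec:E}
Set $\|f\|^2=\int_{\mathbb H}y^{\alpha-1}|f|^2\,dx\,dy$. The letter $p$ always denotes a nonnegative multiple of $\frac12$. For a scalar $f$ and a vector $v$ we define
\[
[f]_n=\sum_{\substack{2m-2p=n\\2p\le m}}\|y^p\p^mf\|,\qquad
[v]'_n=\sum_{\substack{2m-2p+1=n\\2p\le m+1}}\|y^p\p^mv\|,\qquad
\|U\|_n=\sum_{j=0}^n\bigl([\zeta]_j+[v]'_j\bigr).
\]
The system \eqref{sys} is invariant under horizontal rotations and under a scaling. For $\tau\in\R^2$, let $O$ be the rotation about $e_3$ through the angle $\tau_1$, and put
\[
U_\tau(t,x,y)=\bigl(e^{-2\tau_2}\zeta,\ e^{-\tau_2}O^{-1}v\bigr)\bigl(e^{\tau_2}t,\ e^{2\tau_2}Ox,\ e^{2\tau_2}y\bigr).
\]
We let $Z_i=\p/\p\tau_i$ act on this family of solutions, and evaluate at $\tau=0$. Thus each $Z_i$ is a derivation which commutes with $\p_t$, with $\p$, and with multiplication by $y$. On scalars $Z_1=x_1\p_2-x_2\p_1$, while
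\[
Z_2\zeta=(S-2)\zeta,\qquad Z_2\psi=(S-3)\psi,\qquad S=t\p_t+2x\cdot\bar\p+2y\p_y .
\]
The higher-order energy is
\[
E_n(t)=\sum_{2|K|\le n}\|Z^KU(t)\|_{n-2|K|},\qquad Z^K=Z_1^{K_1}Z_2^{K_2}.
\]
At $t=0$ it is a weighted Sobolev norm of the data and contains no time derivatives.

\subsection{Main Result}
\begin{theorem}[Global existence, decay and scattering]\label{main}
Let $\gamma>1$ and suppose that $\alpha\notin\{2,4,6,\dots\}$. There are an even integer $N$ and constants $\varepsilon_0,c,C>0$, depending only on $\gamma$, with the following property. If the initial state is admissible and $\varepsilon=E_N(0)\le\varepsilon_0$, then \eqref{euler} has a unique admissible solution for all $t\ge0$. It is $C^\infty$ up to the vacuum boundary, and
\begin{equation}\label{maindecay}
\sup_{\Omega(t)}\bigl(|v|+|\nabla h-e_3|\bigr)+\sup_x|\zeta(t,x,0)|\le\frac{C\varepsilon}{1+t},\qquad
E_N(t)\le C\varepsilon(1+t)^{C\varepsilon}.
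\end{equation}
Moreover, there is a finite-energy solution $(\zeta_\infty,\psi_\infty)$ of \eqref{linear} such that
\begin{equation}\label{scatter}
\|(\zeta-\zeta_\infty)(t)\|+\|y^{1/2}\p(\psi-\psi_\infty)(t)\|\le C\varepsilon(1+t)^{-c}.
\end{equation}
\end{theorem}

\begin{theorem}[The resonant exponents]\label{main2}
If $\alpha\in\{2,4,6,\dots\}$, then under the same hypotheses on the data the solution exists and satisfies \eqref{maindecay} for $0\le t\le e^{c/\varepsilon}$.
\end{theorem}

\begin{remark}
By \eqref{maindecay}, the physical vacuum condition holds uniformly in time. The constants do not depend on the size of the support of the data. We do not know whether singularities actually form when $\alpha$ is even, and we make no claim about flows with vorticity.
\end{remark}

\subsection{History of prior results}
\subsubsection{The local theory}
A priori estimates in three dimensions were found by Coutand, Lindblad and Shkoller \cite{CLS}. Local well-posedness was proved by Coutand and Shkoller \cite{CS} and by Jang and Masmoudi \cite{JM}. Ifrim and Tataru \cite{IT} gave an Eulerian theory at low regularity with a continuation criterion, which we use.

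\subsubsection{Long-time results with a vacuum boundary}
Sideris \cite{Si2} constructed expanding affine flows. Their stability was proved by Had\v zi\'c and Jang \cite{HJ} and by Shkoller and Sideris \cite{SS}; see also \cite{PHJ}. In these solutions the gas rarefies so quickly that a sound wave covers only a finite Lagrangian distance in infinite time. Global solutions also exist in the presence of friction \cite{LZ}. Near an equilibrium neither effect is available, and sound strikes the boundary infinitely often. For gaseous stars, Makino \cite{Ma} and Jang \cite{Ja} justified the linear approximation of radial motions over long but finite times. To our knowledge, Theorem \ref{main} is the first to give global smooth solutions for all small, localized, irrotational perturbations of an inviscid, undamped equilibrium with a physical vacuum boundary.

\subsubsection{Shocks and dispersion}
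Near a constant state, arbitrarily small compactly supported irrotational data lead to singularities; see Sideris \cite{Si1}, Christodoulou and Miao \cite{CM}, and Klainerman, Wang, Yang and Yu \cite{KWYY}. Dispersion prevents this for plasmas, as shown by Guo \cite{Gu}. For 3-D incompressible water waves, global regularity is due to Wu \cite{Wu} and to Germain, Masmoudi and Shatah \cite{GMS}, and Theorem \ref{main} is a compressible counterpart of their results. The normal modes of the polytropic atmosphere go back to Lamb \cite{La}. Avadanei \cite{Av} has shown that Strichartz estimates can fail at a physical vacuum boundary. The decay estimates below lose a fixed number of derivatives, which is harmless here.

\subsection{Outline of the paper and our methodology}
Sections \ref{sec:not}--\ref{sec:prod} contain Sobolev, elliptic and product estimates. In Section \ref{sec:energy} we show that the growth rate of $E_N$ is bounded by a pointwise norm of the solution. We use the good unknowns of Alinhac \cite{Al}. We also borrow from \cite{CLS,IT} the use of $D_t$ as a commuting field, and from \cite{IT} the idea of counting orders by scaling. Lagrangian labels are avoided because they retain the drift of the particles, which does not decay.

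The linear system has the dispersion relations $\omega^2=\lambda_\nu|k|$, with $\lambda_\nu=1+2\nu/\alpha$ and $\nu=0,1,2,\dots$. In Section \ref{sec:decay} we deduce decay at the rate $1/t$ from the vector fields, in the spirit of Klainerman \cite{Kl} and Wu \cite{Wu}. As in \cite{JK}, this just fails to be integrable and gives an exponential lifespan.

The main new point is in Section \ref{sec:res}. A wave on the branch $\nu$ with group velocity $V$ has wave vector $\pm\lambda_\nu V/(4|V|^3)$. Three waves that travel together can therefore interact only if $\lambda_{\nu_1}+\lambda_{\nu_2}=\lambda_{\nu_3}$, and this forces $\alpha$ to be even. The point of view is that of space-time resonances \cite{GMS}. We implement it by testing the equation against linear waves, as in \cite{IT2}. The infinitely many branches are handled by truncating at a small power of $t$. Section \ref{sec:proof} concludes the proof.

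\section{Notation and Weighted Spaces}\label{sec:not}

Constants in $\lesssim$ depend only on $\gamma$ and on the number of derivatives. We write $\p^m$ for any derivative of order $m$, $\la s\ra=(1+s^2)^{1/2}$, and $\curl=\p\times$. The symbol $\|\cdot\|$ is also used for the norm of $L^2(y^{\alpha-1}dy)$. The even integer $N$ is fixed in Section \ref{sec:proof}.

With $\vartheta=y/(1+y)$, our pointwise norm is
\begin{equation}\label{B}
B(t)=\sum_{q\in\{v,\,\p\zeta\}}\ \sum_{\substack{2m-2p+2|K|\le N/2+3\\ 2p\le m}}\ \sup_{\mathbb H}\ \vartheta^p(1+y)^{m/2}|\p^mZ^Kq| .
\end{equation}

\begin{lemma}\label{sob}
Let $j_0=\lfloor\alpha/2\rfloor+1$. For a smooth function $G$ on $[0,\infty)$,
\begin{align}
y^p|G(y)|&\lesssim\sum_{j\le j_0}\|y^p\p_y^jG\|&&(y\le1),\label{S1}\\
y^p|G(y)|&\lesssim y^{\frac14-\frac\alpha2}\bigl(\|y^pG\|+\|y^{p+\frac12}\p_yG\|\bigr)&&(y\ge1).\label{S2}
\end{align}
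Consequently,
\begin{equation}\label{S3}
B+\sup(1+y)^{-1/2}|\zeta|\lesssim E_{N/2+2j_0+10}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ equal $1$ on $[0,1]$ and vanish beyond $2$. For $y\le1$, Taylor's formula gives
\[
y^p|G(y)|\lesssim\int_y^2s^{p+j_0-1}|\p_s^{j_0}(\chi G)|\,ds .
\]
Since $2j_0>\alpha$, the Cauchy--Schwarz inequality yields \eqref{S1}. The bound \eqref{S2} is the Sobolev inequality on $[y,y+\sqrt y]$. For \eqref{S3}, combine these with $H^2(\R^2)\subset L^\infty$, using \eqref{S2} with exponent $(m+1)/2$ for $\p^mZ^Kq$ and with exponent $0$ for $\zeta$.
\end{proof}

\section{Elliptic estimates and the normal modes}

In this section all functions are smooth on $\overline{\mathbb H}$ and rapidly decreasing.

\subsection{A weighted div-curl estimate}
Let $\mathcal C_n(v)$ be the sum of the norms $\|y^p\p^{m-1}\curl v\|$ over those pairs $(m,p)$ with $m\ge1$ which occur in $[v]'_n$.

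\begin{lemma}\label{divcurl}
For $n\ge0$, $\ [v]'_{n+1}\lesssim[\,y\,\p\cdot v+\alpha w\,]_n+\mathcal C_{n+1}(v)$.
\end{lemma}

\begin{proof}
Let $V=(V_h,V_3)$ be a vector field and $\beta>0$. Integration by parts gives
\begin{multline*}
\int y^{\beta-1}(y\,\p\cdot V+aV_3)V_3\\
=\bigl(a-\tfrac\beta2\bigr)\int y^{\beta-1}V_3^2+\tfrac\beta2\int y^{\beta-1}|V_h|^2+\int y^\beta V_h\cdot(\p_yV_h-\bar\p V_3),
\end{multline*}
as well as
\[
\int y^{\beta+1}|\p V|^2=\int y^{\beta+1}\bigl(|\curl V|^2+(\p\cdot V)^2\bigr)-(\beta+1)\int y^\beta(V\cdot\p V_3-V_3\,\p\cdot V).
\]
Taking $\beta=\alpha+2p$, we obtain
\begin{align}
\|y^pV\|&\lesssim\|y^p(y\,\p\cdot V+aV_3)\|+\|y^{p+1}\curl V\|\qquad\text{if }\alpha+2p<2a,\label{R1}\\
\|y^{p+1}\p V\|&\lesssim\|y^{p+1}\p\cdot V\|+\|y^{p+1}\curl V\|+\|y^pV\|.\label{R2}
\end{align}
Put $F=y\,\p\cdot v+\alpha w$. For $V=\bar\p^i\p_y^jv$,
\begin{equation}\label{R3}
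y\,\p\cdot V+(\alpha+j)V_3=\bar\p^i\p_y^jF-j\,\bar\p^i\p_y^{j-1}\bar\p\cdot u .
\end{equation}
We must bound $\|y^p\p^mv\|$ for $p=m-n/2$ and $\lceil n/2\rceil\le m\le n+1$. By \eqref{R2} and \eqref{R3}, the bound for $(m,p)$ implies the bound for $(m+1,p+1)$ when $m\le n$. So it suffices to treat $m=\lceil n/2\rceil$, for which $p\in\{0,\frac12\}$.

For this $m$ we use \eqref{R1} with $a=\alpha+j$, together with \eqref{R3} and induction on $j$. The condition in \eqref{R1} holds except possibly when $p=\frac12$ and $j=0$. In that case let $V=|\bar\p|^{1/2}\bar\p^{m-1}v$. By \eqref{R1} and \eqref{R2} with $p=0$,
\[
\|y^{1/2}\bar\p^mv\|^2\lesssim\|V\|\,\|y\bar\p V\|\lesssim\bigl\||\bar\p|^{1/2}\bar\p^{m-1}F\bigr\|^2+\bigl\|y|\bar\p|^{1/2}\bar\p^{m-1}\curl v\bigr\|^2 .
\]
Now $\||\bar\p|^{1/2}G\|^2\lesssim\|y^{1/2}\bar\p G\|\,\|y^{1/2}\p_yG\|$, by an integration by parts in $y$. Also $\|y|\bar\p|^{1/2}G\|^2\le\|y^{1/2}G\|\,\|y^{3/2}\bar\p G\|$. These two inequalities finish the proof.
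\end{proof}

The linear part of \eqref{sys} is $\L U=(w+\frac y\alpha\p\cdot v,\ \p\zeta)$. It is skew-symmetric for the norm $(\alpha\|\zeta\|^2+\|y^{1/2}v\|^2)^{1/2}$.

\begin{corollary}\label{coercive}
$\|\L^nU\|_0\lesssim\|U\|_n\lesssim\|U\|_0+\|\L^nU\|_0+\sum_{j\le n}\mathcal C_j(v)$.
\end{corollary}

\begin{proof}
The first inequality follows from the definitions. For the second, we iterate the identity $[\zeta]_{j+1}=[\p\zeta]'_j$ and Lemma \ref{divcurl}. The vector part of $\L^jU$ is curl-free for $j\ge1$, so the curl enters only at the first step. Finally, skew-symmetry gives $\|\L^jU\|_0\lesssim\|U\|_0+\|\L^nU\|_0$ for $j\le n$.
\end{proof}

\subsection{The normal modes}
Let $\ell_\nu(s)$ be the multiple of $e^{-s}L_\nu^{(\alpha-1)}(2s)$ with $\|\ell_\nu\|=1$, where $L^{(\alpha-1)}_\nu$ is the Laguerre polynomial. For $k\in\R^2\setminus\{0\}$, the functions
\[
e_\nu(k,y)=|k|^{\alpha/2}\ell_\nu(|k|y),\qquad\nu=0,1,2,\dots,
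\]
form an orthonormal basis of $L^2(y^{\alpha-1}dy)$. The expansion
\[
f=\frac1{2\pi}\sum_\nu\int e^{ik\cdot x}f_\nu(k)\,e_\nu(k,y)\,dk
\]
is therefore unitary. By Laguerre's equation, $\A$ acts on $f_\nu$ as multiplication by $\omega_\nu^2$, where
\begin{equation}\label{omega}
\omega_\nu(k)=\sqrt{\lambda_\nu|k|},\qquad \lambda_\nu=1+\frac{2\nu}\alpha .
\end{equation}
We let $\Lambda=\A^{1/2}$ be the multiplier $\omega_\nu(k)$.

We have $[f]_1\approx\|\Lambda f\|$, and Lemma \ref{divcurl} with $v=\p f$ gives $[f]_{n+2}\approx[\A f]_n$. Hence
\begin{equation}\label{equiv}
[f]_n\approx\|\Lambda^nf\|\qquad(n\ge0).
\end{equation}
Letting $f_\nu$ concentrate at a single point $k$, and writing $\p=(ik,\p_y)$, we find
\begin{equation}\label{mode}
\|y^p\p^me_\nu(k,\cdot)\|\lesssim\omega_\nu(k)^{2m-2p}\qquad(2p\le m),
\end{equation}
uniformly in $\nu$ and $k$.

\section{Product estimates}\label{sec:prod}

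In Sections \ref{sec:prod}--\ref{sec:res}, $U$ is a smooth admissible solution for which $B$ is smaller than a fixed small constant.

\subsection{Order and growth}
A \emph{factor} is an expression $Q=\p^mZ^Kq$, where $q$ is a component of $v$ or of $\p\zeta$. Its order $o(Q)$ is $2m+2|K|$, except that we subtract $1$ when $q$ is a component of $v$ and $m+|K|\ge1$. A \emph{monomial} is a product
\[
P=c(\p\zeta)\,y^p\,Q_1\cdots Q_r,\qquad r\ge1,\quad c\text{ smooth}.
\]
Its \emph{order} is $\sum o(Q_i)-2p$, and its \emph{growth} is $2p-\sum m_i$. We let $\M_r(d,g)$ be the class of finite sums of monomials with at least $r$ factors, order at most $d$, and growth at most $g$. We write $\M=\M_1$.

The indices $(d,g)$ add under multiplication, and a factor $y^p$ adds $(-2p,2p)$. For monomials with integer $p$,
\begin{equation}\label{rules}
\p\text{ and }\nabla\text{ add }(2,-1),\qquad Z_i\text{ adds }(2,0),\qquad D_t\text{ adds }(1,0).
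\end{equation}
Only the last rule needs an explanation. It holds for $D_ty=Y\in\M(-1,1)$, and for $D_tv=\nabla\zeta\in\M(0,0)$. Next let $f\in\{\zeta,v\}$ and $m+|K|\ge1$, with $m\ge1$ if $f=\zeta$. Then $D_t\p^mZ^Kf-\p^mZ^KD_tf$ is a linear combination of the terms
\begin{equation}\label{Dcomm}
\p^{m'}Z^{K'}(u,Y)\cdot\p\,\p^{m-m'}Z^{K-K'}f,\qquad m'+|K'|\ge1 .
\end{equation}
The indices of such differentiated quantities are computed by giving $\zeta$ the value $(-2,1)$ and $v$ the value $(-1,0)$. With these values each right-hand side in \eqref{sys}, and each of $u\cdot\bar\p$ and $Y\p_y$, adds at most $(1,0)$. This proves \eqref{rules}.

\begin{lemma}\label{product}
Let $P\in\M_r(d,g)$.
\begin{enumerate}
\item[(a)] If $\max(d,d+g)\le N/2+2$, then $|P|\lesssim B^r(1+y)^{g/2}$.
\item[(b)] If $2\le n\le N$, $d\le n-2$ and $d+g\le n-1$, then
\[
\|(1+y)^{(1-g)/2}P\|\lesssim B^{r-1}E_n .
\]
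\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $P$ is a monomial of order exactly $d$ and growth exactly $g$. Choose half-integers $0\le p_i\le m_i/2$ with $\sum p_i=\min(p,\sum m_i/2)$. The numbers $o_i=o(Q_i)-2p_i$ are nonnegative, their sum is $\max(d,d+g)$, and
\begin{equation}\label{alloc}
|P|\lesssim(1+y)^{g/2}\prod_i\vartheta^{p_i}(1+y)^{m_i/2}|Q_i| .
\end{equation}
The $i$th term of the product is at most $B$ when $o_i\le N/2+2$. This proves (a).

For (b), let $o_1$ be the largest of the $o_i$. The other terms are then at most $B$. Since $\vartheta^{p_1}(1+y)^{(m_1+1)/2}\lesssim y^{p_1}+y^{(m_1+1)/2}$, we have
\[
\|\vartheta^{p_1}(1+y)^{(m_1+1)/2}Q_1\|\lesssim E_{o_1+2}.
\]
This suffices if $o_1\le n-2$. If $o_1=n-1$, then $g\ge1$, so that $p_i=m_i/2$ for all $i$ and $p\ge\sum p_i+\frac12$. We may then replace $p_1$ by $(m_1+1)/2$ in \eqref{alloc}, and the bound becomes $E_{o_1+1}=E_n$.
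\end{proof}

We shall use (b) most often in the following forms:
\begin{equation}\label{three}
\begin{aligned}\|P\|&\lesssim B^{r-1}E_N&&\text{for }P\in\M_r(N-2,1),\\
\|y^{1/2}P\|&\lesssim B^{r-1}E_N&&\text{for }P\in\M_r(N-1,0),\\
\|(1+y)^{1/2}P\|&\lesssim B^{r-1}E_N&&\text{for }P\in\M_r(N-2,0).
\end{aligned}
\end{equation}

\subsection{The equations for the potential}
The first equation of \eqref{sys} can be written as
\[
\zeta_t=w-u\cdot\bar\p\zeta+\tfrac y\alpha\bigl(J\,\bar\p\cdot u-\bar\p\zeta\cdot u_y+w_y\bigr).
\]
Together with \eqref{psi} and Bernoulli's law, this gives
\begin{equation}\label{pot}
\psi_t=\zeta+F_1,\qquad\zeta_t=-\A\psi+F_2,
\end{equation}
where
\[
F_1=w\zeta_t-\tfrac12|v|^2,\qquad
F_2=-v\cdot\p\zeta+\tfrac y\alpha\bigl(\zeta_y\,\bar\p\cdot u-\bar\p\zeta\cdot u_y-\p\cdot(w\,\p\zeta)\bigr).
\]
Thus $F_i\in\M_2(0,1)$. Replacing $v$ by $\p\psi$ in the quadratic terms, we write $F_i=F_i^{(2)}+F_i^{(3)}$. Here $F_i^{(3)}\in\M_3(0,1)$, and $F_i^{(2)}$ is a linear combination of terms of the form
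\begin{equation}\label{quad}
\p f\,\p f'\quad\text{and}\quad y\,\p f\,\p^2f',\qquad f,f'\in\{\psi,\zeta\}.
\end{equation}
By Lemma \ref{product}(b), as long as the index on the right is at most $N$,
\begin{equation}\label{Fest}
\begin{gathered}
{}[Z^KF_i]_s\lesssim BE_{s+2|K|+2},\qquad [Z^KF^{(3)}_i]_s\lesssim B^2E_{s+2|K|+2},\\
[Z^K(\p\psi-v)]'_s\lesssim BE_{\max(s+2|K|+1,\,2)} .
\end{gathered}
\end{equation}

\section{Energy estimates}\label{sec:energy}

\begin{proposition}\label{energy}
$E_N(t)\lesssim E_N(0)\exp\bigl(C\int_0^tB(t')\,dt'\bigr)$.
\end{proposition}

\begin{proof}
We consider words $X^I=Z^KD_t^n$, of weight $|I|=2|K|+n$. A subword keeps the order of its letters, and so has the same form.

\medskip\noindent{\bf Step 1. Commutators.}
For $I\ne\emptyset$, let
\[
a_I=X^I\bx,\qquad b_I=X^Iv-D_ta_I .
\]
Thus $a_{D_t}=v$ and $a_{Z_i}=(Z_i\zeta)e_3$, and $b_I=0$ unless $I$ contains some $Z_i$. In Eulerian coordinates, each letter $X$ is the sum of a coordinate derivative ($\p_t$ or $\p_{\tau_i}$) and $a_X\cdot\nabla$. Hence
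\[
[X,\nabla_i]=-\nabla_ia_X\cdot\nabla,\qquad[X,D_t]=b_X\cdot\nabla,\qquad Xb_I=b_{XI}-b_X\cdot\nabla a_I .
\]
Induction on the length of $I$ now gives
\begin{align}
X^I\nabla f&=\nabla X^If-(\nabla a_I^j)\nabla_jf+\sum\pm\nabla a_{I_1}\cdots\nabla a_{I_r}\nabla X^{I_0}f,\label{C1}\\
X^ID_tf&=D_tX^If+b_I\cdot\nabla f+\sum\pm\,b_{I_*}\nabla a_{I_1}\cdots\nabla a_{I_r}\nabla X^{I_0}f.\label{C2}
\end{align}
In each term of these sums the words partition $I$, only $I_0$ may be empty, and at least two words are nonempty. Moreover $|I_*|\ge2$, because $I_*$ contains some $Z_i$.

Recall that $Z_ih=0$ and $D_th=-\frac y\alpha\nabla\cdot v$. By \eqref{rules}, for $I\ne\emptyset$,
\begin{equation}\label{blocks}
\begin{gathered}
\nabla a_I,\ \nabla X^Ih\in\M(|I|,0),\qquad X^Ih\in y\,\M(|I|,-1),\qquad b_I\in\M(|I|-1,1),\\
X^Iv\in\M(|I|-1,0),\qquad \nabla X^Iv,\ X^I\nabla v\in\M(|I|+1,-1).
\end{gathered}
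\end{equation}
The last statement also holds for $I=\emptyset$. For $b_I$ with $n=0$ we have used \eqref{sys} and \eqref{Dcomm} to compute $D_tZ^K\zeta$.

\medskip\noindent{\bf Step 2. The good unknowns.}
Let $\mathcal I$ consist of the words $Z^K$ with $2|K|\le N$ and the words $Z^KD_t^{N-2|K|}$ with $2|K|<N$. For nonempty $I\in\mathcal I$, set
\[
\dot\zeta=a_I\cdot\nabla h-X^Ih=X^I\zeta-a_I\cdot\nabla\zeta,\qquad\dot v=X^Iv-a_I\cdot\nabla v .
\]
We apply $X^I$ to \eqref{eulerh} and use \eqref{C1} and \eqref{C2}. The terms containing $\nabla a_I$ or $D_ta_I$ cancel. Using \eqref{eulerh} once more, we arrive at
\begin{equation}\label{lin}
\begin{aligned}
D_t\dot v+\dot v\cdot\nabla v-\nabla\dot\zeta&=G_1,\\
D_t\dot\zeta-\dot v\cdot\nabla h-\tfrac1\alpha h\nabla\cdot\dot v+\tfrac1\alpha\dot\zeta\,\nabla\cdot v&=G_2 .
\end{aligned}
\end{equation}
The source $G_1$ is a linear combination of the terms
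\[
\mathcal R_1=\nabla a_{I_1}\cdots\nabla a_{I_r}\nabla X^{I_0}h,\qquad
\mathcal R_2=b_{I_*}\nabla a_{I_1}\cdots\nabla a_{I_r}\nabla X^{I_0}v,
\]
and $G_2$ is a linear combination of the terms
\begin{gather*}
\mathcal R_3=X^{I_1}h\;X^{I_2}(\nabla\cdot v),\qquad
\mathcal R_4=y\,\nabla a_{I_1}\cdots\nabla a_{I_r}\nabla X^{I_0}v,\\
\mathcal R_5=b_{I_*}\nabla a_{I_1}\cdots\nabla a_{I_r}\nabla X^{I_0}h .
\end{gather*}
In each term the words partition $I$, and at least two of them are nonempty. For $I=\emptyset$ we set $(\dot\zeta,\dot v)=U$. Then \eqref{lin} holds with $G_1=v\cdot\nabla v$ and $G_2=v\cdot\nabla\zeta+\frac1\alpha\zeta\,\nabla\cdot v$.

\medskip\noindent{\bf Step 3. Analysis of the remainders.}
We claim that
\begin{equation}\label{G}
\|y^{1/2}G_1\|+\|G_2\|\lesssim BE_N .
\end{equation}
This is clear for $I=\emptyset$. In each $\mathcal R_j$ we put the block with the heaviest word in $L^2$, using \eqref{blocks} and \eqref{three}. That word has weight at most $N-1$. It has weight at most $N-2$ if the term contains $b_{I_*}$ and the heaviest word is not $I_*$.

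The other words have weight at most $N/2$, so Lemma \ref{product}(a) bounds the corresponding blocks pointwise:
\begin{gather*}
|\nabla a|+|\nabla X^{I_0}h|\lesssim B\quad(I_0\neq\emptyset),\qquad |b|\lesssim B(1+y)^{1/2},\\
|\nabla X^{I_0}v|+|X^{I_2}\nabla v|+y^{-1}|X^{I_1}h|\lesssim B(1+y)^{-1/2}.
\end{gather*}
The undifferentiated $\nabla h$ is bounded. Since at least two words are nonempty, at least one factor $B$ appears. It remains to check the weights.

\emph{Bounds for $\mathcal R_1$.} The heaviest block lies in $\M(N-1,0)$.

\emph{Bounds for $\mathcal R_2$.} If the heaviest block is $b$, it lies in $\M(N-2,1)$, and the decay of $\nabla X^{I_0}v$ absorbs the weight $y^{1/2}$. If it is some $\nabla a$, it lies in $\M(N-2,0)$, and the product of the remaining blocks is $O(B)$. If it is $\nabla X^{I_0}v$, then $y^{1/2}\nabla X^{I_0}v\in\M(N-2,0)$, and the third line of \eqref{three} absorbs the growth of $b$.

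\emph{Bounds for $\mathcal R_3$.} The heaviest block, together with the factor $y$ contained in $X^{I_1}h$, lies in $\M(N-2,1)$.

\emph{Bounds for $\mathcal R_4$.} If $I_0$ is heaviest, then $y\nabla X^{I_0}v\in\M(N-2,1)$. Otherwise the heaviest block lies in $\M(N-1,0)$, and $y|\nabla X^{I_0}v|\lesssim By^{1/2}$.

\emph{Bounds for $\mathcal R_5$.} Either the heaviest block is $b\in\M(N-2,1)$, or it lies in $\M(N-2,0)$ and absorbs the growth of $b$.

This proves \eqref{G}.

\medskip\noindent{\bf Step 4. The energy identity.}
Let
\[
\mathcal E=\sum_{I\in\mathcal I}\int_{\Omega(t)}\bigl(h^\alpha|\dot v|^2+\alpha h^{\alpha-1}\dot\zeta^2\bigr)\,d\bx .
\]
The measure $h^\alpha d\bx$ is transported by the flow. The principal terms of \eqref{lin} contribute $2\int\nabla\cdot(h^\alpha\dot\zeta\dot v)\,d\bx=0$ to $\mathcal E'$. Therefore
\[
\mathcal E'\lesssim B\mathcal E+BE_N\mathcal E^{1/2}.
\]

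\medskip\noindent{\bf Step 5. Coercivity.}
Let $I\in\mathcal I$ be nonempty. Either $a_I=(Z^K\zeta)e_3$, or $n\ge2$ and $a_I=Z^KD_t^{n-1}v\in\M(N-2,0)$. In both cases $\|a_I\|\lesssim E_N$, and so
\[
\|(\dot\zeta,\dot v)-X^IU\|_0\lesssim BE_N .
\]
If $n\ge2$, then $X^Iv\in\M(N-1,0)$, and $X^I\zeta\in\M(N-2,1)$ because $D_t^2\zeta\in\M(0,1)$. The linear part of $X^IU$ is $\L^nZ^KU$, and the remaining monomials have at least two factors. By \eqref{three},
\[
\|X^IU-\L^nZ^KU\|_0\lesssim BE_N .
\]
Finally, \eqref{psi} gives $\curl Z^Kv=-Z^K(\p w\times\p\zeta)\in\M_2(2|K|+1,-1)$. Hence $\mathcal C_j(Z^Kv)\lesssim BE_N$ for $j\le N-2|K|$. Since $B$ is small, Corollary \ref{coercive} shows that $\mathcal E\approx E_N^2$. Gronwall's inequality completes the proof.
\end{proof}

\section{Decay estimates}\label{sec:decay}

\subsection{The linear flow}
Let $(r,\theta)$ be polar coordinates for $k$.

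\begin{lemma}\label{osc}
There is an absolute constant $j_1\ge1$ such that, for $g$ supported in $\{\frac12\le|k|\le2\}$ and $T>0$,
\[
\sup_x\Bigl|\int e^{i(k\cdot x+T|k|^{1/2})}g(k)\,dk\Bigr|\lesssim T^{-1}\sum_{i\le1,\ j\le j_1}\|\p_r^i\p_\theta^jg\|_{L^2}.
\]
\end{lemma}

\begin{proof}
We may assume that $T\ge1$. Expand $g=\sum g_l(r)e^{il\theta}$, and write $rg_l(r)$ as the integral of its derivative. It then suffices to show that, for $\frac12\le r_1\le2$,
\[
\Bigl|\int_{1/2}^{r_1}\!\!\int_0^{2\pi}e^{i(r|x|\cos\theta+T\sqrt r+l\theta)}\,d\theta\,dr\Bigr|\lesssim\la l\ra^CT^{-1}.
\]
If $|x|\le T/10$, the $r$-derivative of the phase is monotone and at least $T/4$, which gives the bound. Otherwise, stationary phase expresses the inner integral as
\[
e^{iT\sqrt r}\sum_\pm s^{-1/2}e^{\pm is}A_\pm(s),\qquad s=r|x|,\qquad |A_\pm|+s|A_\pm'|\lesssim\la l\ra^C .
\]
Van der Corput's lemma in $r$ then gives $\la l\ra^C|x|^{-1/2}T^{-1/2}$. For both tools see \cite[Ch.~VIII]{St}.
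\end{proof}

We measure profiles in the norm
\[
\|f\|_{\Y^s}=\sum_{i\le1,\ j\le j_1}\Bigl(\sum_\nu\bigl\|\la\omega_\nu\ra^s(r\p_r)^i\p_\theta^jf_\nu\bigr\|^2_{L^2(dk)}\Bigr)^{1/2}.
\]
By an \emph{operator of degree $m$} we mean $\mathcal T=\p^m\Lambda^{-\iota}$, where $\iota\in\{0,1\}$ and $\iota\le m$. By \eqref{equiv},
\begin{equation}\label{L2}
\|(1+y)^{m/2}\mathcal Te^{it\Lambda}f\|\lesssim\|\la\Lambda\ra^{2m}f\| .
\end{equation}

\begin{proposition}\label{disp}
Let $s_0=2j_0+5$. If $\mathcal T$ has degree $m$, $2p\le m$ and $t>0$, then
\begin{equation}\label{KS}
\sup_{\mathbb H}\ \vartheta^p(1+y)^{(m-1)/2}|\mathcal Te^{it\Lambda}f|\lesssim t^{-1}\|f\|_{\Y^{2m-2p+s_0}} .
\end{equation}
Let $R\ge1$, and suppose that $f_\nu(k)=0$ whenever $\nu\le R$ and $R^{-2}\le|k|\le R^2$. Then the right-hand side may be multiplied by $R^{-c_1}$, where $c_1=\min(\alpha,\frac12)$.
\end{proposition}

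\begin{proof}
Let $\mu=\max(\frac12-\alpha,0)<\frac12$, and write $\omega=\omega_\nu(k)$. We first bound the modes. For $y\ge1$, \eqref{S2} and \eqref{mode} give
\[
y^{m/2}|\p^me_\nu|\lesssim y^{\mu/2}\omega^m\la\omega\ra .
\]
The same bound with one more horizontal derivative gains a factor $\omega/(y^{1/2}|k|)$. Interpolating, and using $\omega/|k|=\lambda_\nu/\omega$, we obtain
\[
y^{m/2}|\p^me_\nu|\lesssim(\lambda_\nu/\omega)^\mu\,\omega^m\la\omega\ra\qquad(y\ge1).
\]
For $y\le1$ we use \eqref{S1} and \eqref{mode}. Since $2m-2p\ge m\ge\iota$, the two regions together give
\begin{multline}\label{amp}
\vartheta^p(1+y)^{(m-1)/2}\omega^{-\iota}\bigl(|\p^me_\nu|+y|\p^{m+1}e_\nu|\bigr)\\
\lesssim\bigl(1+(\lambda_\nu/\omega)^\mu\bigr)\la\omega\ra^{2m-2p+2j_0+2}.
\end{multline}
By homogeneity, $r\p_r$ acts on the amplitude $\omega^{-\iota}\p^me_\nu$ as $y\p_y$ plus a constant. The derivative $\p_\theta$ acts only on the powers of $k$ in $\p^m$. So \eqref{amp} bounds all derivatives of the amplitude that are needed in Lemma \ref{osc}.

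Now decompose $f_\nu$ smoothly into pieces $f_{\nu,\kappa}$ supported where $|k|\sim\kappa\in2^{\mathbb Z}$, and let $\omega=\sqrt{\lambda_\nu\kappa}$. After rescaling, Lemma \ref{osc} with $T=t\omega$ supplies the factor $\kappa/(t\omega)=\omega/(t\lambda_\nu)$. The contribution of $f_{\nu,\kappa}$ to the left-hand side of \eqref{KS} is therefore at most
\[
Ct^{-1}(\omega/\lambda_\nu)^{1-\mu}\la\omega\ra^{-2}\,\|f_{\nu,\kappa}\|_{\Y^{2m-2p+s_0}} .
\]
Because $2-2\mu>1$, the series $\sum_{\nu,\kappa}(\omega/\lambda_\nu)^{2-2\mu}\la\omega\ra^{-4}$ converges, and the Cauchy--Schwarz inequality proves \eqref{KS}.

Under the additional hypothesis, only terms with $\nu>R$, or $\omega\lesssim R^{-1/2}$, or $\omega\gtrsim R$ occur. This part of the series is $O(R^{-(1-2\mu)})=O(R^{-2c_1})$.
\end{proof}

\subsection{The nonlinear flow}
Define
\[
\Theta^K=Z^K\zeta+i\Lambda Z^K\psi,\qquad F^K=Z^KF_2+i\Lambda Z^KF_1,\qquad f^K=e^{-it\Lambda}\Theta^K .
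\]
By \eqref{pot}, $\p_tf^K=e^{-it\Lambda}F^K$. By \eqref{equiv} and \eqref{Fest},
\begin{equation}\label{Theta}
\|\la\Lambda\ra^s\Theta^K\|\lesssim E_{\max(s+2|K|+1,\,2)},\qquad
\|\la\Lambda\ra^sF^K\|\lesssim BE_{s+2|K|+3}.
\end{equation}

\begin{proposition}\label{profile}
Let $c_0=2j_1+3$ and $N_0=N/2+s_0+c_0+5$, and suppose that $N_0\le N$ and $tB\le1$. Then
\begin{gather}
\|f^K\|_{\Y^s}\lesssim E_{s+2|K|+c_0}\qquad\text{if }s+2|K|+c_0\le N,\label{Yest}\\
B+\sup_x|\zeta(t,x,0)|\lesssim(1+t)^{-1}E_{N_0}.\label{Best}
\end{gather}
\end{proposition}

\begin{proof}
On the coefficients $\Theta^K_\nu$, the field $Z_1$ acts as $\p_\theta$. Since the modes are covariant under dilations, $x\cdot\bar\p+y\p_y$ acts as $-r\p_r-2-\frac\alpha2$. Moreover $\Lambda(S-3)=(S-2)\Lambda$, so that $\Theta^{K+(0,1)}=(S-2)\Theta^K$. We insert $\p_t\Theta^K=i\Lambda\Theta^K+F^K$ and use $2r\p_r\omega_\nu=\omega_\nu$. The result is
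\[
2e^{it\omega_\nu}\,r\p_rf^K_\nu=tF^K_\nu-\Theta^{K+(0,1)}_\nu-(6+\alpha)\Theta^K_\nu .
\]
Together with \eqref{Theta} and $tB\le1$, this proves \eqref{Yest}.

For $t\le1$, \eqref{Best} follows from \eqref{S3}. For $t\ge1$, let $B'$ be defined as in \eqref{B} with $\p\psi$ in place of $v$. Since $Z^K\zeta=\operatorname{Re}\Theta^K$ and $Z^K\psi=\Lambda^{-1}\operatorname{Im}\Theta^K$, Proposition \ref{disp} and \eqref{Yest} bound both $B'$ and $|\zeta(t,x,0)|$ by $Ct^{-1}E_{N_0}$. By \eqref{psi} and the Leibniz rule, $B\lesssim B'+B^2$. As $B$ is small, \eqref{Best} follows.
\end{proof}

\section{The absence of quadratic resonances}\label{sec:res}

This is the only section in which the hypothesis $\alpha\notin\{2,4,6,\dots\}$ is used directly.

\begin{proposition}\label{trilinear}
Suppose that $\alpha\notin\{2,4,6,\dots\}$. For $i=1,2,3$, let $\mathcal T_i$ be an operator of degree $m_i\le2$, and let $G_i$ be either $e^{it\Lambda}f_i$ or its complex conjugate. If $2p\le m_1+m_2+m_3-1$, then there is $c_2=c_2(\gamma)\in(0,1)$ such that for $t\ge1$,
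\begin{equation}\label{tri}
\Bigl|\int_{\mathbb H}y^{\alpha-1+p}\prod_{i=1}^3\mathcal T_iG_i\,dx\,dy\Bigr|\lesssim t^{-1-c_2}\prod_{i=1}^3\|f_i\|_{\Y^{s_0+4}} .
\end{equation}
\end{proposition}

\begin{proof}
Denote the integral by $\mathcal I(f_1,f_2,f_3)$, and normalize so that $\|f_i\|_{\Y^{s_0+4}}=1$. We have $y^p\le(1+y)^{(m_1+m_2+m_3-1)/2}$. Hence $\mathcal I$ can be estimated by applying \eqref{KS} to any one of its three factors and \eqref{L2} to the other two. This gives $|\mathcal I|\lesssim t^{-1}$, so we may assume that $t$ is large.

Let $R=t^\beta$ and $\varrho=t^{-1/10}$, where $\beta>0$ is small and will be fixed at the end. The exponents $C$ below do not depend on $\beta$.

\medskip\noindent{\bf Step 1. Truncation.}
Let $\chi$ be a radial cutoff which equals $1$ for $R^{-2}\le|k|\le R^2$, is supported in $\frac12R^{-2}\le|k|\le2R^2$, and satisfies $|r\p_r\chi|\lesssim1$. Define
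\[
f^{\rm in}_\nu=\mathbf 1_{\nu\le R}\,\chi f_\nu .
\]
Both $f^{\rm in}$ and $f-f^{\rm in}$ are bounded in $\Y^{s_0+4}$. We apply the second part of Proposition \ref{disp} to the factors $f_i-f_i^{\rm in}$, and find that
\[
|\mathcal I(f_1,f_2,f_3)-\mathcal I(f_1^{\rm in},f_2^{\rm in},f_3^{\rm in})|\lesssim t^{-1}R^{-c_1}.
\]

\medskip\noindent{\bf Step 2. Smoothing the profiles.}
Let $f^\flat_\nu$ be the convolution of $f^{\rm in}_\nu$, in the variable $k$, with a radial mollifier at scale $\varrho$. As $\varrho\ll R^{-2}$, it is supported where $\frac14R^{-2}\le|k|\le4R^2$. The convolution commutes with $\p_\theta$, and its commutator with $r\p_r$ is bounded on $L^2$ uniformly in $\varrho$. Also $\|\nabla_kf^{\rm in}\|_{L^2}\lesssim R^2$. Hence
\[
\|f^\flat\|_{\Y^{s_0+4}}\lesssim R^C,\qquad\|\la\Lambda\ra^4(f^{\rm in}-f^\flat)\|\lesssim R^C\varrho,\qquad\|\nabla_k^jf^\flat_\nu\|_{L^\infty}\lesssim\varrho^{-1-j}.
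\]
We estimate the difference $f^{\rm in}-f^\flat$ by \eqref{L2}, and one of the other two factors by \eqref{KS}. This gives
\[
|\mathcal I(f_1^{\rm in},f_2^{\rm in},f_3^{\rm in})-\mathcal I(f_1^\flat,f_2^\flat,f_3^\flat)|\lesssim t^{-1}R^C\varrho .
\]

\medskip\noindent{\bf Step 3. The oscillatory integral.}
After integration in $x$ and $y$, $\mathcal I(f_1^\flat,f_2^\flat,f_3^\flat)$ is a sum over $\nu_1,\nu_2,\nu_3\le R$ of integrals
\[
\iint e^{it\Phi}A(k_1,k_2)\,dk_1\,dk_2,\qquad\Phi=\sum_{i=1}^3\sigma_i\,\omega_{\nu_i}(k_i),\qquad k_3=-k_1-k_2 .
\]
Here $\sigma_i=-1$ if $G_i$ is a conjugate, and $\sigma_i=1$ otherwise. The amplitude $A$ is the product of the three smoothed profiles (conjugated and reflected when $\sigma_i=-1$) with the integral in $y$ of $y^{\alpha-1+p}$ times three differentiated modes.

Derivatives of the modes in $k$ are combinations of the functions $y^i\p_y^je_\nu$, with coefficients of size $O(R^C)$. These functions and their products with $y^p$ are $O(R^C)$ in $L^2(y^{\alpha-1}dy)$ and in $L^\infty$. This follows from Lemma \ref{sob} and \eqref{mode}, where we insert extra horizontal derivatives to meet the restriction $2p\le m$. Therefore $\|A\|_{C^3}\lesssim R^C\varrho^{-6}$.

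We claim that on the support of $A$,
\begin{equation}\label{nonres}
|\nabla_{k_1}\Phi|+|\nabla_{k_2}\Phi|\gtrsim R^{-C}.
\end{equation}
Let $V_i=\sigma_i\nabla\omega_{\nu_i}(k_i)$, so that $\nabla_{k_i}\Phi=V_i-V_3$ for $i=1,2$. By \eqref{omega},
\[
k_i=\sigma_i\lambda_{\nu_i}H(V_i),\qquad H(V)=\frac V{4|V|^3},\qquad R^{-C}\lesssim|V_i|\lesssim R^C .
\]
Since $k_1+k_2+k_3=0$,
\[
\Bigl(\sum_{i=1}^3\sigma_i\lambda_{\nu_i}\Bigr)H(V_3)=\sum_{i=1}^2\sigma_i\lambda_{\nu_i}\bigl(H(V_3)-H(V_i)\bigr).
\]
The right-hand side is $O(R^C|\nabla\Phi|)$. If the three signs agree, the coefficient on the left has modulus at least $3$. If they do not, then after relabeling its modulus is
\[
|\lambda_{\nu_1}+\lambda_{\nu_2}-\lambda_{\nu_3}|=\frac2\alpha\Bigl|\frac\alpha2+\nu_1+\nu_2-\nu_3\Bigr|\ge\frac2\alpha\operatorname{dist}\Bigl(\frac\alpha2,\mathbb Z\Bigr)>0 .
\]
This proves \eqref{nonres}.

The derivatives of $\Phi$ up to order four, the measure of the support, and the number of triples $(\nu_1,\nu_2,\nu_3)$ are all $O(R^C)$. Three integrations by parts in $(k_1,k_2)$ therefore give
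\[
|\mathcal I(f_1^\flat,f_2^\flat,f_3^\flat)|\lesssim R^C\varrho^{-6}t^{-3}\le R^Ct^{-2}.
\]
We now fix $\beta$ so that $R^C\le t^{1/20}$. Then \eqref{tri} holds with $c_2=\min(\beta c_1,\frac1{20})$.
\end{proof}

\section{Proof of Theorem \ref{main} (The Main Result)}\label{sec:proof}

We fix an even integer $N\ge4(s_0+c_0+5)$ and set $N_1=N-s_0-c_0-5$. Then $N_0\le N_1$.

\subsection{Local existence and continuation}
We use the following consequence of \cite[Theorems 1, 2 and 4]{IT} for the force-free equations. Suppose that the data are smooth up to the boundary of a bounded smooth domain, on which $h=0$ and $\nabla h\ne0$. Then there is a unique local solution, smooth up to the boundary. It continues for as long as $v$ is bounded in $C^1$, $h$ is bounded in $C^2$, $|\nabla h|$ is bounded below on the boundary, and the boundary does not touch itself. By the change of frame described after \eqref{static}, the same is true for \eqref{euler}.

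\begin{lemma}\label{local}
An admissible state generates a unique smooth admissible solution on a maximal interval $[0,T_*)$, and its support is bounded on compact subintervals. If $E_N$ is bounded and $B\le\frac12$ on $[0,T_*)$, then $T_*=\infty$.
\end{lemma}

\begin{proof}
We first check that disturbances of \eqref{static} travel at finite speed. Extend $h$ by zero into the vacuum, and let
\[
e=\tfrac12\rho|v|^2+e_0,\qquad e_0=\tfrac\alpha{\alpha+1}h^{\alpha+1}-h^\alpha z+\tfrac1{\alpha+1}z_+^{\alpha+1}.
\]
By Young's inequality $e_0\ge0$, with equality only when $h=z_+$. Smooth solutions satisfy
\[
e_t+\nabla\cdot\bigl(\rho v(\tfrac12|v|^2+h-z)\bigr)=0 .
\]
We have $\rho(h-z)^2\lesssim(h+|z|)e_0$. Indeed, both sides are homogeneous of degree $\alpha+2$, and the inequality is clear near the rays $h=z>0$ and $h=0>z$. The flux is thus at most $C(|v|+\sqrt{h+|z|})\,e$. Integrating over cones, we see that the equilibrium is invaded at a speed of at most $C(|v|+\sqrt{h+|z|})$.

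Let the perturbation be supported in $|\bx|\le R_0$. Choose a smooth convex function $\chi\ge0$ which vanishes for $|\bx|\le10R_0$ and grows quadratically. Replacing $h$ by $(h-\chi)_+$ gives data on a bounded domain. These satisfy the physical vacuum condition, because $z-\chi$ is concave with a positive maximum.

For a short time, the resulting solution equals \eqref{static} in the shell $2R_0\le|\bx|\le5R_0$. We continue it by \eqref{static} outside the shell, and this proves existence. The flow stays irrotational, since the vorticity solves a linear homogeneous equation along particle paths.

Conversely, suppose that a solution has its perturbation supported in $|\bx|\le R_0$. Starting at any time $t_0$, we can glue it across the shell to the solution with data $((z-\chi)_+,0)$. The gluing is valid on a time interval whose length does not depend on $t_0$. This reduces uniqueness to the bounded case.

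Finally, suppose that $T_*<\infty$, that $E_N$ is bounded, and that $B\le\frac12$. By \eqref{S3}, the speed found above is $O(\la\bx\ra^{1/2})$. The support therefore stays in a fixed ball up to time $T_*$. We glue at a time $t_0$ close to $T_*$. Near the perturbation, the boundary is a graph, $\p_zh\ge\frac23$, and $B$ controls $v$ in $C^1$ and $h$ in $C^2$. So the glued solution continues past $T_*$, and hence so does the original one. This is a contradiction.
\end{proof}

\subsection{The bootstrap argument}
By \eqref{S3}, $B(0)\lesssim\varepsilon$. Suppose that
\begin{equation}\label{boot}
B(t)\le\frac{\sqrt\varepsilon}{1+t}\qquad\text{on }[0,T],\quad T<T_* .
\end{equation}
We shall improve this to $B\lesssim\varepsilon/(1+t)$, with a constant independent of $T$.

\medskip\noindent{\bf Step 1. Slow growth at top order.}
Proposition \ref{energy} gives $E_N\lesssim\varepsilon(1+t)^\delta$, with $\delta=C\sqrt\varepsilon$. By \eqref{Yest} and \eqref{Theta}, for $2|K|\le N_1$,
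\begin{equation}\label{slow}
\|f^K\|_{\Y^{s_0+5}}+\|\la\Lambda\ra^{N-1-2|K|}f^K\|\lesssim\varepsilon(1+t)^\delta .
\end{equation}

\medskip\noindent{\bf Step 2. Convergence of the profiles.}
Let $2|K|\le N_1$ and $1\le t_1\le t_2\le\min(2t_1,T)$. Put $g=f^K(t_2)-f^K(t_1)$. With $\la\cdot,\cdot\ra$ the inner product associated to $\|\cdot\|$,
\[
\|g\|^2=\int_{t_1}^{t_2}\Bigl(\la Z^KF_2,e^{it\Lambda}g\ra+i\la Z^KF_1,e^{it\Lambda}\Lambda g\ra\Bigr)dt .
\]
By \eqref{slow}, both $g$ and $\Lambda g$ have norm $O(\varepsilon t_1^\delta)$ in $\Y^{s_0+4}$.

By \eqref{Fest}, the contribution of the $F_i^{(3)}$ to the integrand is at most
\[
CB^2E_N\,\varepsilon t^\delta\lesssim\varepsilon^3t^{-2+2\delta}.
\]
By \eqref{quad} and the Leibniz rule, the contribution of the $F_i^{(2)}$ is a sum of integrals of the form \eqref{tri}. Their first two profiles are among the $f^{K'}$ with $K'\le K$, and the third is $g$ or $\Lambda g$. The indices $(p,m_1,m_2,m_3)$ are $(0,1,1,0)$ or $(1,1,2,0)$, so Proposition \ref{trilinear} applies. It bounds this contribution by $C\varepsilon^3t^{-1-c_2+3\delta}$.

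If $\varepsilon_0$ is small, we conclude that
\begin{equation}\label{cauchy}
\|f^K(t_2)-f^K(t_1)\|\lesssim\varepsilon\,t_1^{-c_2/4}.
\end{equation}

\medskip\noindent{\bf Step 3. Uniform bounds at lower order.}
We interpolate between \eqref{cauchy} and \eqref{slow}. For $s+2|K|\le N_1$,
\[
\|\la\Lambda\ra^s(f^K(t_2)-f^K(t_1))\|\lesssim\varepsilon\,t_1^{-c_2/(4N)+\delta}.
\]
We take $\varepsilon_0$ so small that $\delta\le c_2/(8N)$. Summing over dyadic intervals, and using \eqref{slow} for $t\le1$, we obtain $\|\la\Lambda\ra^s\Theta^K(t)\|\lesssim\varepsilon$ on $[0,T]$. By \eqref{equiv} and the last inequality in \eqref{Fest},
\[
E_{N_1}\lesssim\varepsilon+BE_N\lesssim\varepsilon .
\]

\medskip\noindent{\bf Step 4. Sharp decay.}
Since $N_0\le N_1$, \eqref{Best} now gives
\[
B(t)+\sup_x|\zeta(t,x,0)|\lesssim\frac\varepsilon{1+t}\qquad\text{on }[0,T].
\]
This improves \eqref{boot} when $\varepsilon_0$ is small. By continuity, the bound holds on all of $[0,T_*)$.

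Proposition \ref{energy} then yields $E_N\lesssim\varepsilon(1+t)^{C\varepsilon}$, and Lemma \ref{local} shows that $T_*=\infty$. Since $\nabla h-e_3=-J^{-1}\p\zeta$, we have proved \eqref{maindecay}.

\subsection{Scattering}
By \eqref{cauchy} with $K=0$, the profile $f^0(t)$ converges to a limit $f_\infty$, and $\|f^0(t)-f_\infty\|\lesssim\varepsilon(1+t)^{-c_2/4}$. Define real functions $\zeta_\infty$ and $\psi_\infty$ by
\[
\zeta_\infty+i\Lambda\psi_\infty=e^{it\Lambda}f_\infty .
\]
They solve \eqref{linear}, and \eqref{scatter} follows from $\|y^{1/2}\p\psi\|^2=\alpha\|\Lambda\psi\|^2$. This completes the proof of Theorem \ref{main}. \qed

\subsection{The resonant exponents}
We now prove Theorem \ref{main2}. Propositions \ref{energy} and \ref{profile} and Lemma \ref{local} hold for every $\alpha>0$. Suppose that $B\le C_1\varepsilon/(1+t)$ on $[0,T]$, where $C_1\varepsilon$ is small and $C_1\varepsilon\log(1+T)\le1$. Proposition \ref{energy} gives $E_N\lesssim\varepsilon$. Then \eqref{Best} gives
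\[
B+\sup_x|\zeta(t,x,0)|\le\frac{C\varepsilon}{1+t},
\]
with $C$ independent of $C_1$. We choose $C_1=2C$. By continuity and Lemma \ref{local}, the solution exists and obeys these bounds for as long as $C_1\varepsilon\log(1+t)\le1$. \qed

\end{document}
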